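\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\def\T{{\mathbb T}}
\def\cc{{\mathcal C}}
\def\ve{\varepsilon}
\def\dd{\mathrm{d}}
\def\harm{\mathrm{HARM}_\lambda}
\def\nh{n^{\mathsf{HARM}}_\lambda}
\def\nw{n^{\mathsf{RW}}_\lambda}
\DeclareMathOperator{\Cov}{Cov}

\title{Monotonicity of the dimension of harmonic measure for biased random walk on a Galton--Watson tree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let a Galton--Watson tree have a non-degenerate offspring distribution with finite mean $m>1$. We prove that the Hausdorff dimension of the harmonic measure of the $\lambda$-biased random walk has a continuous and strictly positive derivative in $\lambda$ on the whole transient range $(0,m)$. This settles a question of Lyons, Pemantle and Peres. For trees without leaves, we also show that the average number of children along the harmonic ray increases strictly on $(0,m)$, that the average along the walk increases strictly on $[1,m)$, and that the first average always exceeds the second. These three statements answer a question and prove a conjecture of Lin.

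\smallskip
\noindent{\bf AMS 2020 Classification Numbers.} 60J80, 60K37, 60E15.
\end{abstract}

\section{Introduction}

Let $\T$ be a Galton--Watson tree with root $e$ and offspring distribution $(p_k)$. We assume that $p_0=0$, that $p_k<1$ for every $k$, and that $m=\sum kp_k$ is finite. A vertex $x$ has height $|x|$ and children $x1,\dots,x\nu(x)$, and we put $\nu=\nu(e)$. From a vertex $x\ne e$, the $\lambda$-biased random walk moves to the parent with probability $\lambda/(\lambda+\nu(x))$ and to each child with probability $1/(\lambda+\nu(x))$. From $e$ it moves to a uniformly chosen child.

For $0\le\lambda<m$ the walk is a.s.\ transient \cite{Ly90}. Erasing its loops leaves an infinite ray, the \emph{harmonic ray}, whose law given $\T$ is the $\lambda$-harmonic measure. Declare two rays that separate at height $n$ to be at distance $\exp(-n)$, so that the set of all rays has Hausdorff dimension $\log m$. Lyons, Pemantle and Peres \cite{LPP95,LPP96} proved that the dimension of the $\lambda$-harmonic measure is a.s.\ a constant $d_\lambda<\log m$, with $d_0=E[\log\nu]$. In \cite{LPP97} they asked whether $d_\lambda$ is monotone in $\lambda$.

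Lin \cite{Lin} and Rousselin \cite{Rou} independently expressed $d_\lambda$ through the law of the effective conductance of $\T$. Rousselin evaluated this expression numerically for two offspring distributions. Lin deduced from it that $d_\lambda>d_0$ for all $\lambda\in(0,m)$, and that
\begin{equation}\label{eq:limits}
\lim_{\lambda\to0^+}d_\lambda=d_0,\qquad \lim_{\lambda\to m^-}d_\lambda=\log m .
\end{equation}
The comparison of two positive biases is Question~1 of \cite{Lin} and, to our knowledge, has remained open. Our main result resolves it.

\begin{theorem}\label{thm:dim}
The function $\lambda\mapsto d_\lambda$ is continuously differentiable on $(0,m)$, and its derivative is strictly positive at every point. Hence, by \eqref{eq:limits}, it is an increasing bijection from $[0,m)$ onto $[E[\log\nu],\log m)$.
\end{theorem}

No moment beyond the first is assumed, and vertices with one child are allowed. The first assertion also holds for supercritical trees with leaves, as explained at the end of Section~\ref{sec:dim}.

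The difficulty is that the law of the conductance is not explicit and varies with $\lambda$. In Section~\ref{sec:esc} we write the logarithmic derivative of the conductance as a series along the harmonic ray. In Section~\ref{sec:fkg} we observe that the conductances of the subtrees branching off this ray, although dependent, satisfy the FKG lattice condition. The resulting correlation inequality says, roughly, that well-conducting trees lose a smaller fraction of their conductance when the bias grows. In Section~\ref{sec:dim} we use stationarity to write the derivative of $d_\lambda$ as a single covariance, to which this inequality applies. The FKG inequality for product measures already plays an important role in \cite{Lin}.

\smallskip
The same method applies to the degrees seen along random paths. Let $\nh$ be the limit of $n^{-1}\sum_{k<n}\nu(x_k)$ when $(x_k)$ is the harmonic ray, and let $\nw$ be the limit when $(x_k)$ is the trajectory of the walk. Lin \cite{Lin} showed that both are a.s.\ finite constants, that $m<\nh<m^{-1}\sum k^2p_k$, and that $\nh>\nw$ for $0<\lambda\le1$.

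\begin{theorem}\label{thm:children}
\begin{enumerate}
\item[(i)] The function $\lambda\mapsto\nh$ is strictly increasing on $(0,m)$.
\item[(ii)] The function $\lambda\mapsto\nw$ is strictly increasing on $[1,m)$.
\item[(iii)] For every $\lambda\in(0,m)$, we have $\nh>\nw$.
\end{enumerate}
\end{theorem}

Assertions (i) and (ii) answer the two parts of Question~2 of \cite{Lin}, and (iii) is the conjecture stated after Theorem~2 there. The interval in (ii) cannot be replaced by $(0,m)$, since $\nw$ is not monotone on $(0,1)$ \cite{Lin}. In Section~\ref{sec:children} we prove all three assertions in the stronger form of stochastic inequalities between the stationary laws of the number of children.

The monotonicity of the speed, also raised in \cite{LPP97}, is a separate problem that we do not treat. Partial results can be found in \cite{SWX,Sch}.

\section{Escape probability and its derivative}\label{sec:esc}

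From now on $0<\lambda<m$, and we write
\[
a=\lambda-1,\qquad \partial=\lambda\,\frac{\dd}{\dd\lambda}.
\]
Attach an extra parent to $e$. For $x\in\T$, let $\beta_x$ be the probability, given $\T$, that the walk started at $x$ never visits the parent of $x$. Put
\[
\cc_x=\sum_{i=1}^{\nu(x)}\beta_{xi},\qquad U_x=\lambda+\cc_x,\qquad q_x=1-\beta_x .
\]
Thus $\cc_x$ is the effective conductance of the descendant tree of $x$. The index is omitted when $x=e$. We use the following standard facts, for which see \cite{Aid} and \cite[Section~2]{Lin}. By Rayleigh's principle, $\beta_x$ is nonincreasing in $\lambda$. Almost surely, for all $x$ and all $\lambda\in(0,m)$,
\begin{equation}\label{eq:basic}
\beta_x=\frac{\cc_x}{U_x},\qquad q_x=\frac{\lambda}{U_x},\qquad 0<q_x<\min(1,\lambda).
\end{equation}
In particular $U_x>1$ and $a+\cc_x>a+\beta_x>0$. If $e=x_0,x_1,\dots,x_n=x$ is the path from the root to $x$, the harmonic ray passes through $x$ with probability
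\begin{equation}\label{eq:flow}
\harm(x)=\prod_{k=1}^{n}\frac{\beta_{x_k}}{\cc_{x_{k-1}}}
=\frac{\beta_x}{\cc}\prod_{k=1}^{n-1}\frac1{U_{x_k}}\qquad(n\ge1).
\end{equation}

For $|x|=n\ge1$, set $J_k(x)=\cc_{x_k}-\beta_{x_{k+1}}$ for $0\le k<n$, and $J_n(x)=\beta_x$. The branching property gives the usual many-to-one formula: for measurable $\Phi\ge0$,
\begin{equation}\label{eq:mto}
E\Big[\sum_{|x|=n}\Phi\big(J_0(x),\dots,J_n(x)\big)\Big]=m^nE\big[\Phi(J_0,\dots,J_n)\big].
\end{equation}
Here $J_0,\dots,J_n$ are independent and $J_n$ has the law of $\beta$. Each of $J_0,\dots,J_{n-1}$ is distributed as a sum of $\hat\nu-1$ independent copies of $\beta$, where $\hat\nu$ is independent of these copies and $P(\hat\nu=k)=kp_k/m$.

Define
\[
\rho=\sum_{n\ge0}\rho_n,\qquad \rho_0=1,\qquad
\rho_n=\sum_{|x|=n}\harm(x)\prod_{k=1}^nq_{x_k}.
\]

\begin{lemma}\label{lem:deriv}
For each $\lambda_1<m$, the variable $\sup_{\lambda\le\lambda_1}\rho$ has finite moments of all orders. Almost surely, $\beta$ is a continuously differentiable function of $\lambda\in(0,m)$, with
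\begin{equation}\label{eq:deriv}
\partial\log\beta=-\rho q,\qquad \partial\log q=\rho\beta,\qquad
\partial\log\cc=1-\rho,\qquad \partial\log U=1-\rho\beta .
\end{equation}
Moreover,
\begin{equation}\label{eq:positive}
1+a\rho>0\qquad\text{and}\qquad \lambda+a\rho q>0 .
\end{equation}
\end{lemma}

For $\lambda$ below the minimal offspring number, differentiability of $\beta$ was proved by Song, Wang and Xiang \cite{SWX}, following A\"id\'ekon. Schwarzfischer \cite{Sch} differentiates the law of $\beta$ on all of $(0,m)$ when $\nu\ge4$, and derives the first formula in \eqref{eq:deriv} formally. We need the lemma without these restrictions.

\begin{proof}
Fix $\lambda_1<m$. Let $M_0=1$ and, for $n\ge1$, let $M_n=\max_{|x|=n}\prod_{k=1}^{n-1}q_{x_k}$, evaluated at bias $\lambda_1$. Then $\rho_n\le M_n$ for all $\lambda\le\lambda_1$. At bias $\lambda_1$ we have $q_{x_k}\le\lambda_1/(\lambda_1+J_k(x))$ for $k<n$, so \eqref{eq:mto} gives
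\[
E[M_n^s]\le m\,\theta_s^{\,n-1},\qquad\text{where}\quad
\theta_s=mE\Big[\Big(\frac{\lambda_1}{\lambda_1+J_0}\Big)^s\Big].
\]
As $s\to\infty$, $\theta_s$ tends to $mP(J_0=0)=p_1<1$. Hence $\sum_nM_n$ belongs to $L^s$ for all large $s$, which proves the first claim.

Let $\lambda<\tilde\lambda\le\lambda_1$, and mark by a tilde the quantities evaluated at $\tilde\lambda$. By \eqref{eq:basic}, the numbers $\Delta_x=1-\tilde\beta_x/\beta_x\in[0,1]$ satisfy
\[
\Delta_x=\frac{\tilde\lambda-\lambda}{\tilde U_x}
+\frac{\lambda}{\tilde U_x}\sum_{i=1}^{\nu(x)}\frac{\beta_{xi}}{\cc_x}\,\Delta_{xi}.
\]
After $n$ iterations of this identity the remainder is at most $(\lambda/\tilde\lambda)^n$. Therefore
\[
\frac{\beta-\tilde\beta}{\tilde\lambda-\lambda}
=\frac{\beta}{\tilde U}\sum_{n\ge0}\ \sum_{|x|=n}\harm(x)\prod_{k=1}^n\frac{\lambda}{\tilde U_{x_k}} .
\]
The $n$th term of the series is at most $M_n$. It follows that $\beta$, and likewise every $\beta_x$, is a.s.\ continuous in $\lambda$. Each term is then continuous in $(\lambda,\tilde\lambda)$, and the series converges uniformly. So $\beta$ has the continuous derivative $-\beta\rho/U$, which is the first formula in \eqref{eq:deriv}. The others follow from $q=1-\beta$, $\cc=\lambda\beta/q$ and $U=\lambda/q$.

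Finally, \eqref{eq:positive} is obvious if $\lambda\ge1$. If $\lambda<1$, it follows from $q_x<\lambda$, which gives $\rho<1/(1-\lambda)$.
\end{proof}

\section{Correlation inequality along the harmonic ray}\label{sec:fkg}

We use the FKG inequality \cite{FKG} in the following form, see \cite{KR}. Let $f$ be a probability density with respect to a product measure on a finite product of real intervals, and suppose that
\begin{equation}\label{eq:lattice}
f(u\vee v)f(u\wedge v)\ge f(u)f(v)\qquad\text{for all }u,v.
\end{equation}
Then, under this density, two coordinatewise nonincreasing functions have nonnegative covariance whenever the covariance exists. Condition \eqref{eq:lattice} holds if all mixed second derivatives of $\log f$ are nonnegative. It is preserved when $f$ is multiplied by a positive function of a single coordinate.

Put $c_*=\max(1-\lambda,0)$, so that $\cc>\beta>c_*$.

\begin{proposition}\label{prop:fkg}
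Let $Y$ be independent of $\T$, with values in an interval $I\subset[0,\infty)$. Let $\alpha>0$ be a measurable function on $I$, and let $w>0$ be a smooth, nonincreasing, log-convex function on $(0,\infty)$. Suppose that $\alpha(Y)\,\cc\,w(\cc+Y)$ is integrable, and let $\langle\cdot\rangle$ denote expectation under the probability measure with density proportional to it.

Let $F=F(\cc,Y)\ge0$ and $G=G(\cc,Y)$ be coordinatewise nonincreasing on $(c_*,\infty)\times I$, with $\langle|G|\rangle$, $\langle\rho F\rangle$ and $\langle\rho F|G|\rangle$ finite. Then
\[
\langle FG\rangle\ge\langle F\rangle\langle G\rangle
\qquad\text{and}\qquad
\langle\rho FG\rangle\ge\langle\rho F\rangle\langle G\rangle .
\]
\end{proposition}

\begin{proof}
Fix $n\ge1$. Sample $(\T,Y)$ from the tilted measure, and then a vertex $x$ of height $n$ with probability $\harm(x)$. For $(j_0,\dots,j_n)\in[0,\infty)^n\times(c_*,1)$, define
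\[
c_{n-1}=j_{n-1}+j_n,\qquad c_k=j_k+\frac{c_{k+1}}{\lambda+c_{k+1}}\quad(0\le k\le n-2).
\]
These functions take values in $(c_*,\infty)$, and $c_k$ equals $\cc_{x_k}$ at the point $(J_0(x),\dots,J_n(x))$. By \eqref{eq:flow} and \eqref{eq:mto}, the vector $(J_0(x),\dots,J_n(x),Y)$ has a density proportional to
\begin{equation}\label{eq:spine}
\alpha(y)\,j_n\,w(c_0+y)\prod_{k=1}^{n-1}\frac1{\lambda+c_k}
\end{equation}
with respect to the product of the original laws of $J_0,\dots,J_n,Y$.

Call a smooth function of $(j_0,\dots,j_n,y)$ \emph{good} if its first derivatives are nonnegative and its mixed second derivatives are nonpositive. Coordinates are good, and so are sums of good functions. If $c$ is good and $\chi$ is smooth, nondecreasing and concave, then $\chi(c)$ is good, because for distinct coordinates $u,v$,
\[
(\chi\circ c)_{uv}=\chi''(c)\,c_uc_v+\chi'(c)\,c_{uv}\le0 .
\]
By downward induction on $k$, every $c_k$ is good. Hence so are $\log(\lambda+c_k)$ and $-\log w(c_0+y)$. The density \eqref{eq:spine} therefore satisfies \eqref{eq:lattice}.

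Both $F(c_0,y)$ and $G(c_0,y)$ are nonincreasing in every coordinate, which gives the first inequality. The function
\[
R=(1-j_n)\prod_{k=1}^{n-1}\frac{\lambda}{\lambda+c_k}
\]
is nonnegative and nonincreasing as well. It represents $\prod_{k=1}^nq_{x_k}$, so its conditional mean given $(\T,Y)$ is $\rho_n$. Applying the FKG inequality to $RF$ and $G$, we get
\[
\langle\rho_nFG\rangle\ge\langle\rho_nF\rangle\langle G\rangle .
\]
For $n=0$ this is the first inequality. Summing over $n\ge0$ gives the second.
\end{proof}

\section{Derivative of the dimension}\label{sec:dim}

Let $\T^+$ be an independent copy of $\T$, and mark by a superscript $+$ the quantities attached to it. Set
\begin{equation}\label{eq:zSh}
z=\frac{qq^+}{\lambda},\qquad S=a+\beta^++\cc=U-q^+=U(1-z),\qquad
h=\frac{\beta^+\cc}{S}=\frac{\beta\beta^+}{1-z}.
\end{equation}
By \eqref{eq:basic} we have $1-z>\max(\beta,\beta^+)$, so
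\begin{equation}\label{eq:hbound}
0<h\le\frac{h}{1-z}\le1 .
\end{equation}
Let $Q$ be the probability measure with density $h/E[h]$; we also write $Q[\cdot]$ for its expectation. It is invariant under the exchange of $\T$ and $\T^+$. We rely on two results of Lin \cite[Sections 4 and 5]{Lin} and Rousselin \cite[Section 4]{Rou}.
\begin{enumerate}
\item[(A)] The law of $\T$ under $Q$ is stationary for the Markov chain that replaces a tree by the descendant tree of the child $x$ of its root with probability $\beta_x/\cc$.
\item[(B)] The dimension is given by $d_\lambda=Q[\log U]$.
\end{enumerate}
Introduce also
\[
L=-\log z=\log U+\log U^+-\log\lambda,\qquad
g=1-\frac{\beta}{1-z}=\frac{a+\beta^+}{S},\qquad g^+=1-\frac{\beta^+}{1-z}.
\]
Note that $g$ and $g^+$ lie in $(0,1)$.

\begin{lemma}\label{lem:cov}
The function $\lambda\mapsto d_\lambda$ is continuously differentiable on $(0,m)$, and
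\begin{equation}\label{eq:cov}
2\,\partial d_\lambda=\Cov_Q\Big(L,\frac{-1}{1-z}\Big)+2\,Q\big[\rho g\,(Q[L]-L)\big].
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{eq:deriv}, $\partial\log z=\rho\beta+\rho^+\beta^+-1$. Since $q-\beta z/(1-z)=g$, we obtain
\begin{equation}\label{eq:dlogh}
\partial\log h=-\rho q-\rho^+q^++\frac{z}{1-z}\,\partial\log z
=-\rho g-\rho^+g^+-\frac{z}{1-z}.
\end{equation}
With \eqref{eq:hbound}, this gives $|\partial h|\le1+\rho+\rho^+$. We also have $|\partial\log U|\le\rho$ and $0\le\log U\le\log(m+\nu)$, and the last variable is square integrable. By Lemma~\ref{lem:deriv} and dominated convergence, $E[h]$ and $E[h\log U]$ are continuously differentiable and may be differentiated under the expectation. Thus (B) yields
\[
\partial d_\lambda=Q[\partial\log U]+\Cov_Q(\log U,\partial\log h).
\]
Since $U=\cc/\beta$,
\[
\partial\log U=\sum_{|x|=1}\frac{\beta_x}{\cc}\,\partial\log\beta_x-\partial\log\beta .
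\]
Applying (A) to the integrable function $\partial\log\beta=-\rho q$ of the tree, we see that $Q[\partial\log U]=0$. The symmetry of $Q$ and $h$ now gives $2\,\partial d_\lambda=\Cov_Q(L,\partial\log h)$. Substituting \eqref{eq:dlogh} and using symmetry once more, we get \eqref{eq:cov}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dim}]
Take $Y=a+\beta^+$, with values in $I=(\max(a,0),\lambda)$. In terms of $\cc$ and $Y$,
\[
h=\frac{(Y-a)\,\cc}{\cc+Y},\qquad
hg=\frac{Y(Y-a)\,\cc}{(\cc+Y)^2},\qquad
L=\log\frac{\lambda+\cc}{\lambda-Y}.
\]
Both $h$ and $L$ are increasing in each variable on $(c_*,\infty)\times I$.

Apply the second inequality of Proposition~\ref{prop:fkg} to the weight $hg$, that is, with $w(s)=s^{-2}$, taking $F=1$ and $G=Q[L]-L$. Writing $\bar\rho=Q[\rho g]/Q[g]$, we find
\begin{align*}
2\,Q\big[\rho g\,(Q[L]-L)\big]&\ge2\bar\rho\,Q\big[g\,(Q[L]-L)\big]\\
&=-\bar\rho\,\Cov_Q(L,g+g^+)
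=\bar\rho\,\Cov_Q\Big(L,\frac{\beta+\beta^+}{1-z}\Big).
\end{align*}
The identity $\lambda(1-z)=a+\beta+\beta^+-\beta\beta^+$ can be rewritten as
\[
\frac{\beta+\beta^+}{1-z}=\lambda+h-\frac{a}{1-z}.
\]
Together with \eqref{eq:cov}, this leads to
\begin{equation}\label{eq:final}
2\,\partial d_\lambda\ \ge\ \bar\rho\,\Cov_Q(L,h)+(1+a\bar\rho)\,\Cov_Q\Big(L,\frac{-1}{1-z}\Big).
\end{equation}

The first covariance is nonnegative, by the first inequality of Proposition~\ref{prop:fkg} applied to the weight $h$, with $w(s)=s^{-1}$, $F=1-h$ and $G=-L$. The factor $1+a\bar\rho$ is strictly positive by \eqref{eq:positive}. Since $-1/(1-z)=-1/(1-\exp(-L))$ is a strictly increasing function of $L$, the second covariance is strictly positive unless $L$ is $Q$-a.s.\ constant.

Suppose that $L$ is constant. As $Q$ is equivalent to $P$, under which $U$ and $U^+$ are independent, $U$ is then a.s.\ constant. So are $\cc$ and $\beta$, and therefore so is $\nu=\cc/\beta$, contrary to our assumption. Hence $\partial d_\lambda>0$.
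\end{proof}

\noindent{\bf Remark.} Suppose that $p_0>0$ and $1<m<\infty$, and condition $\T$ on survival. The vertices with infinitely many descendants form a leafless Galton--Watson tree with the same mean $m$, in which the probability of having one child lies in $(0,1)$; see \cite[Chapter~5]{LP}. For $0<\lambda<m$, deleting the excursions of the walk into finite subtrees leaves the $\lambda$-biased walk on this reduced tree. The two walks have the same harmonic ray. So $d_\lambda$ has a continuous and strictly positive derivative on $(0,m)$ in this case too.

\section{Number of children along the ray and along the walk}\label{sec:children}

We keep the notation \eqref{eq:zSh}, and write $E_k$ for expectation when the root of $\T$ is given $k$ children. Put
\[
V_0=\frac{\lambda\beta^+}{S}=\frac{q\beta^+}{1-z},\qquad
V_1=\frac{\cc}{S}=\frac{\beta}{1-z},\qquad V=V_0+V_1 .
\]
By exchangeability, $E_k[V_1]=kE_k[\beta^+/S]$, so $E_k[V]=(\lambda+k)E_k[\beta^+/S]$. The formulas of \cite[Section~6]{Lin}, the second of which rests on A\"id\'ekon's invariant measure \cite{Aid}, can thus be written as
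\[
\nh=\frac{E[\nu h]}{E[h]},\qquad \nw=\frac{E[\nu V]}{E[V]} .
\]
For a positive integrable weight $Z$ and an integer $j\geq1$, let
\[
\tau(Z)=\tau_j(Z)=\frac{E[Z;\,\nu\ge j]}{E[Z]} .
\]
Then $\nh=\sum_j\tau_j(h)$ and $\nw=\sum_j\tau_j(V)$. If $P(\nu\ge j)\in\{0,1\}$, then $\tau_j(Z)$ does not depend on $Z$. We therefore fix $j$ with $0<P(\nu\ge j)<1$; there is at least one such $j$. Theorem~\ref{thm:children} follows from Propositions~\ref{prop:ray}, \ref{prop:walk} and \ref{prop:compare} below by summing over $j$.

We will use the elementary fact that $\tau(Z_1)\ge\tau(Z_2)$ when $E_k[Z_1]/E_k[Z_2]$ is nondecreasing in $k$, with strict inequality when this ratio is strictly increasing.

To separate the two trees, we write $S^{-1}=\int_0^\infty e^{-tS}\dd t$ and $S^{-2}=\int_0^\infty te^{-tS}\dd t$. Below, a prime denotes a derivative in $t$, and integrals without limits are over $t\in(0,\infty)$. Define
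\[
\phi(t)=E[e^{-t\beta}],\qquad \kappa(t)=E[\beta e^{-t(a+\beta)}],\qquad
\gamma_k(t)=E_k[\cc e^{-t\cc}]=-k\phi'(t)\phi(t)^{k-1}.
\]
Let $\langle\cdot\rangle_t$ be the expectation under the density proportional to $\beta e^{-t\beta}$, and put $r(t)=\langle\rho q\rangle_t$. By \eqref{eq:deriv} and the branching property,
\begin{equation}\label{eq:r}
E\big[(-\partial\beta)\,e^{-t(a+\beta)}\big]=r(t)\kappa(t),\qquad
E_k\big[(-\partial\cc)\,e^{-t\cc}\big]=r(t)\gamma_k(t).
\end{equation}

\begin{lemma}\label{lem:mono}
\begin{enumerate}
\item[(a)] For $i=1,2$, the functions $\langle\rho q^i\rangle_t$, $\langle q^i\rangle_t$ and $E[q^ie^{-t\beta}]/\phi(t)$ are nondecreasing in $t\geq0$. In particular, $r$ is nondecreasing and $-\phi'/\phi$ is nonincreasing.
\item[(b)] If $\chi\ge0$ is nondecreasing (resp.\ nonincreasing), then $\int\chi\kappa\phi^k\big/\int\kappa\phi^k$ is nonincreasing (resp.\ nondecreasing) in $k\ge1$.
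\end{enumerate}
\end{lemma}

\begin{proof}
We have $\beta e^{-t\beta}=\cc\,w(\cc)$, where $w(s)=(\lambda+s)^{-1}\exp(-ts/(\lambda+s))$ is decreasing and log-convex. The derivative in $t$ of $\langle\rho q^i\rangle_t$ is the covariance of $\rho q^i$ and $-\beta$ under $\langle\cdot\rangle_t$. It is nonnegative by Proposition~\ref{prop:fkg}, with $Y=0$, $F=q^i$ and $G=-\beta$. The other two derivatives in (a) are covariances of two decreasing functions of $\beta$, so they are nonnegative too.

In (b), passing from $k$ to $k+1$ multiplies the weight $\kappa\phi^k$ by the decreasing function $\phi$. The claim is then Chebyshev's correlation inequality.
\end{proof}

\begin{proposition}\label{prop:ray}
We have $\partial\tau(h)>0$ for all $\lambda\in(0,m)$.
\end{proposition}

\begin{proof}
Differentiating $h=\beta^+\cc/S$ gives
\[
-\partial h=\frac{\lambda\beta^+\cc+(-\partial\beta^+)\,\cc\,(a+\cc)+(-\partial\cc)\,\beta^+(a+\beta^+)}{S^2},
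\]
where all three terms are nonnegative. Put $\omega_k=\kappa\gamma_k$. By \eqref{eq:r} and Tonelli's theorem,
\begin{equation}\label{eq:dh}
E_k[h]=\int\omega_k,\qquad
E_k[-\partial h]=\int t\big(\lambda\omega_k+r\,(a\omega_k-\omega_k')\big).
\end{equation}
Let $\omega(t)=\sum_kp_k\omega_k(t)=E[\beta^+\cc e^{-tS}]$ and $H=E[h]$. Then
\begin{equation}\label{eq:omega}
\int\omega=-\int t\omega'=H,\qquad a\omega-\omega'\ge0,
\end{equation}
the last inequality holding because $a+S=(a+\beta^+)+(a+\cc)>0$. Furthermore, $\sum_{k\ge j}p_k\omega_k=u\omega$, where
\[
u(t)=\frac{\sum_{k\ge j}kp_k\phi(t)^{k-1}}{\sum_{k\ge1}kp_k\phi(t)^{k-1}}
\]
is smooth and strictly decreasing on $(0,\infty)$.

Set $N=t\big(\lambda\omega+r(a\omega-\omega')\big)\ge0$. Differentiation under the expectation is justified as in Lemma~\ref{lem:cov}, so summing \eqref{eq:dh} against $p_k$ gives
\[
-\partial H=\int N,\qquad -\partial E[h;\,\nu\ge j]=\int uN+\int t\,r\,\omega\,|u'| .
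\]
In particular all these integrals are finite, and
\[
H\,\partial\tau(h)=\int(\tau(h)-u)N-\int t\,r\,\omega\,|u'| .
\]
For $s>0$, let $\ve_s(t)=H^{-1}\int_0^s\omega-\mathbf 1_{\{t\le s\}}$. Since $\tau(h)=H^{-1}\int u\omega$, we have $\tau(h)-u(t)=\int_0^\infty|u'(s)|\,\ve_s(t)\,\dd s$. By Fubini's theorem,
\[
H\,\partial\tau(h)=\int_0^\infty|u'(s)|\,K(s)\,\dd s,\qquad\text{where}\quad
K(s)=\int\ve_sN-s\,r(s)\,\omega(s).
\]
It remains to show that $K(s)>0$.

The function $\ve_s(t)$ is negative for $t<s$ and positive for $t>s$. As $r$ is nondecreasing and $a\omega-\omega'\ge0$, replacing $r(t)$ by $r(s)$ in $N$ cannot increase $\int\ve_sN$. By \eqref{eq:omega} and an integration by parts,
\[
-\int\ve_s\,t\,\omega'=\int_0^s\omega+\int_0^st\omega'=s\,\omega(s).
\]
Consequently, using $\int\ve_s\omega=0$,
\[
K(s)\ge\big(\lambda+ar(s)\big)\int\ve_s\,t\,\omega
=\big(\lambda+ar(s)\big)\int\ve_s\,(t-s)\,\omega .
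\]
The last integral is strictly positive, and so is $\lambda+ar(s)$ by \eqref{eq:positive}.
\end{proof}

\begin{proposition}\label{prop:walk}
The function $\lambda\mapsto\tau(V)$ is strictly increasing on $[1,m)$.
\end{proposition}

\begin{proof}
We have $V=1-az/(1-z)$, which lies in $(0,1]$ for $\lambda\ge1$. Hence $\tau(V)$ is continuous on $[1,m)$, and it suffices to prove that $\partial\tau(V)>0$ when $\lambda>1$. From $\partial\log z=\rho\beta+\rho^+\beta^+-1$ and $\lambda(1-z)-a=\beta^++\beta q^+$, we obtain $-\partial V=W_0+W_1$, where
\begin{align*}
W_0&=\frac{z\beta^+(1+a\rho^+)}{(1-z)^2}=\beta^+q^+(1+a\rho^+)\Big(\frac1S+\frac{q^+}{S^2}\Big),\\
W_1&=\frac{z\beta\,(q^++a\rho)}{(1-z)^2}=\frac{q^+\cc\,(q^++a\rho)}{S^2}.
\end{align*}
Since $1-z\ge1-1/\lambda$, Lemma~\ref{lem:deriv} allows us to differentiate under the expectation:
\begin{equation}\label{eq:dtau}
\partial\tau(V)=\frac{E[W_0+W_1]}{E[V]}\,\big(\tau(V)-\tau(W_0+W_1)\big).
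\end{equation}

Using \eqref{eq:r} and $\rho\,\cc=\cc-\partial\cc$, we compute
\begin{align*}
E_k[V_0]&=\lambda\int\kappa\phi^k,& E_k[W_0]&=\int\chi_0\kappa\phi^k,\\
E_k[V_1]&=k\int\kappa\phi^k,& E_k[W_1]&=k\int\chi_1\kappa\phi^k,
\end{align*}
with
\[
\chi_0(t)=\big\langle q(1+a\rho)(1+tq)\big\rangle_t,\qquad
\chi_1(t)=t\,\frac{E[q^2e^{-t\beta}]+a(1+r(t))E[qe^{-t\beta}]}{\phi(t)} .
\]
As $a>0$, both functions are nondecreasing by Lemma~\ref{lem:mono}(a). By part (b) of that lemma, $E_k[W_i]/E_k[V_i]$ is nonincreasing in $k$ for $i=0,1$. Also $E_k[V_1]/E_k[V_0]=k/\lambda$. Thus
\[
\tau(W_0)\le\tau(V_0),\qquad \tau(W_1)\le\tau(V_1),\qquad \tau(V_0)<\tau(V_1).
\]
Exchanging the two trees and using $q,q^+<1$, we also see that $E[W_1]<E[W_0]$ and $E[V_0]<E[V_1]$. It follows that
\[
\tau(W_0+W_1)\le\frac{E[W_0]\,\tau(V_0)+E[W_1]\,\tau(V_1)}{E[W_0]+E[W_1]}
<\frac{\tau(V_0)+\tau(V_1)}2<\tau(V).
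\]
By \eqref{eq:dtau}, the proof is complete.
\end{proof}

\begin{proposition}\label{prop:compare}
We have $\tau(h)>\tau(V)$ for all $\lambda\in(0,m)$.
\end{proposition}

\begin{proof}
By \eqref{eq:dh} and $E_k[V]=(\lambda+k)\int\kappa\phi^k$,
\[
\frac{E_k[h]}{E_k[V]}=\frac{k}{\lambda+k}\cdot\frac{\int(-\phi'/\phi)\,\kappa\phi^k}{\int\kappa\phi^k}.
\]
The first factor is strictly increasing in $k$. The second is positive, and it is nondecreasing in $k$ by Lemma~\ref{lem:mono}. So the ratio is strictly increasing, which proves the claim.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Aid} E.~A\"id\'ekon, Speed of the biased random walk on a Galton--Watson tree, \emph{Probab. Theory Related Fields} 159 (2014), 597--617.

\bibitem{FKG} C.~M.~Fortuin, P.~W.~Kasteleyn and J.~Ginibre, Correlation inequalities on some partially ordered sets, \emph{Comm. Math. Phys.} 22 (1971), 89--103.

\bibitem{KR} S.~Karlin and Y.~Rinott, Classes of orderings of measures and related correlation inequalities. I. Multivariate totally positive distributions, \emph{J. Multivariate Anal.} 10 (1980), 467--498.

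\bibitem{Lin} S.~Lin, Harmonic measure for biased random walk in a supercritical Galton--Watson tree, \emph{Bernoulli} 25 (2019), 3652--3672. arXiv:1707.01811.

\bibitem{Ly90} R.~Lyons, Random walks and percolation on trees, \emph{Ann. Probab.} 18 (1990), 931--958.

\bibitem{LPP95} R.~Lyons, R.~Pemantle and Y.~Peres, Ergodic theory on Galton--Watson trees: speed of random walk and dimension of harmonic measure, \emph{Ergodic Theory Dynam. Systems} 15 (1995), 593--619.

\bibitem{LPP96} R.~Lyons, R.~Pemantle and Y.~Peres, Biased random walks on Galton--Watson trees, \emph{Probab. Theory Related Fields} 106 (1996), 249--264.

\bibitem{LPP97} R.~Lyons, R.~Pemantle and Y.~Peres, Unsolved problems concerning random walks on trees, in \emph{Classical and Modern Branching Processes}, Springer, New York, 1997, 223--237.

\bibitem{LP} R.~Lyons and Y.~Peres, \emph{Probability on Trees and Networks}, Cambridge University Press, 2016.

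\bibitem{Rou} P.~Rousselin, Invariant measures, Hausdorff dimension and dimension drop of some harmonic measures on Galton--Watson trees, \emph{Electron. J. Probab.} 23 (2018). arXiv:1708.06965.

\bibitem{Sch} F.~Schwarzfischer, A proof of the Lyons--Pemantle--Peres monotonicity conjecture for high offspring laws, arXiv:2611.25882 (2026).

\bibitem{SWX} H.~Song, L.~Wang and K.~Xiang, Monotonicity of the speed for biased random walk on Galton--Watson tree, arXiv:1610.08151 (2016).

\end{thebibliography}

\end{document}
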